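\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\Af{\mathbb A}
\def\O{\mathcal O}
\def\cC{\mathcal C}
\def\cX{\mathcal X}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Vanishing theorems and plurigenera]{Failure of pluricanonical vanishing and of invariance of plurigenera in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct smooth projective threefolds with ample canonical divisor and $H^1(2K_X)\neq 0$. More generally, $H^i(mK_X)$ can be non-zero for any $i\ge 1$ and $m\ge 2$ once the dimension is at least $i+2m-2$. As an application, we show that each plurigenus $P_m$, $m\ge 2$, can jump by an arbitrarily large amount in a smooth family of canonically polarized varieties of dimension $2m-1$.
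\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The starting point of this paper is Enokizono's study \cite{Eno} of vanishing theorems and adjoint linear systems in characteristic $p>0$. We consider the most basic adjoint systems, the pluricanonical systems $|mK_X|$ of a smooth projective variety with $K_X$ ample. Our aim is to show that two of their fundamental properties over $\mathbb C$, the vanishing of higher cohomology and the deformation invariance of the dimension, are lost from dimension three on, however large $p$ is.

\subsection{Vanishing theorems}

Raynaud \cite{Ray} disproved Kodaira vanishing for surfaces in each positive characteristic, and Mukai \cite{Muk} extended his construction to all dimensions. Further examples, some of them Fano, are found in \cite{LaRa}, \cite{Kov} and \cite{Tot}. The vanishing can be recovered under additional hypotheses. For instance, Theorems~1.1 and 1.3 in \cite{Eno} give $H^1(-D)=0$ for suitably positive divisors $D$ which have enough sections.

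The known results for multiples of $K_X$ are much stronger. Ekedahl \cite{Eke} proved that a minimal surface of general type satisfies $H^1(mK_X)=0$ for all $m\ge 2$, except possibly when $p=m=2$. If $X$ is a smooth $n$-fold with $K_X$ ample and $p$ is large compared with $n$, the same circle of ideas gives $H^{n-1}(mK_X)=0$ for $m\ge 2$ (\cite[Section~II.6]{Kol}). This suggests that Kodaira vanishing for $mK_X$ might hold in all degrees when $p$ is large compared with $n$. Our first result says that it does not:

\begin{theorem}[Corollary~\ref{vancor}]\label{introvan}
Let $i\ge 1$, $m\ge 2$ and $n\ge i+2m-2$. Over any algebraically closed field of positive characteristic, there exists a smooth projective $n$-fold $X$ with $K_X$ ample and $H^i(X,mK_X)\neq 0$.
\end{theorem}

In particular, $H^1(2K_X)\neq 0$ occurs on threefolds for every $p$. By Ekedahl's theorem, three is the least possible dimension when $p$ is odd.

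The varieties are obtained by Mukai's inductive construction, with $p$ replaced by a large power $q$ and with a particular choice of the covering degrees. The new ingredient is the following computation of their cohomology in even degrees (for the terminology, see Definition~\ref{tango}):

\begin{theorem}[Theorem~\ref{cohthm}]\label{introcoh}
Let $X$ be a smooth projective $n$-fold with a Tango structure of level $q$ whose line bundle $N$ is ample. Assume that Kodaira vanishing holds on the associated inseparable cover of $X$. If $0<2j<n$ and $q>4j(n+2)$, then $K_X$ is ample, $H^i(X,-jK_X)=0$ for $i<2j$, and
$$
H^{2j}(X,-jK_X)\cong H^0(X,j(qN-K_X)).
$$
\end{theorem}

\subsection{Plurigenera}

By Siu's theorem \cite{Siu}, the plurigenera $P_m(X)=h^0(mK_X)$ are constant in smooth families of complex projective varieties of general type. In positive and mixed characteristic, plurigenera can jump for elliptic surfaces (\cite{KaUe}), and Suh \cite{Suh} showed that $P_1$ can jump for surfaces with ample canonical divisor. For pairs $(X,\Delta)$, Brivio \cite{Bri} and Koll\'ar \cite{Kol2} gave examples in which all sufficiently divisible plurigenera jump. In their examples $\Delta\neq 0$, and $K_X+\Delta$ is semi-ample but not ample.

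These results leave open the central case for moduli theory: the fibers are smooth, there is no boundary, $K_X$ is ample and $m\ge 2$. Invariance then holds for surfaces when $p\neq 2$ by \cite{Eke}, and we know of no earlier counter-example in any dimension. We settle this case negatively for all $m$ and all $p$:

\begin{theorem}[Corollary~\ref{plurcor}]\label{introplur}
Let $m\ge 2$, $n\ge 2m-1$ and $\delta\ge 1$. Over any algebraically closed field of positive characteristic, there exists a smooth projective family $\cX\to B$ of $n$-folds over a smooth pointed curve $(B,0)$ such that every $K_{X_t}$ is ample and
$$
P_m(X_0)\ge P_m(X_t)+\delta\qquad\text{for all } t\neq 0.
$$
\end{theorem}

Thus the bigenus of a smooth canonically polarized threefold is not a deformation invariant in any positive characteristic. Our families are of equal characteristic, and we do not know whether the bound $2m-1$ is optimal for $m\ge 3$ and large $p$.

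\subsection{Structure of the paper}
Section~2 collects our conventions. In Section~3, we resolve the structure sheaf by means of an inseparable cover and prove Theorem~\ref{introcoh}. Section~4 gives the Raynaud--Mukai construction at level $q$ and in families, and follows the class $qN-K$ through it. In Section~5, we construct a family of Tango curves carrying sections which do not deform. In Section~6, we build the varieties over these curves and prove Theorems~\ref{introvan} and \ref{introplur}.

\section{Notations and terminology}

\begin{itemize}
\item The base field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ with $e\ge 1$.

\item A {\em family} is a smooth projective morphism $V\to B$ with connected fibers, where $B$ is $\Spec k$ or a smooth connected curve. We write $V_t$ for the fiber over a closed point $t$. The differential $d$ and the canonical class $K_V$ are taken relative to $B$.

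\item Line bundles are mostly written additively. We often use the same letter for a divisor or a line bundle and for its pull-back.

\item We say that {\em Kodaira vanishing holds} on a smooth projective variety $Y$ if $H^b(Y,-A)=0$ for all ample line bundles $A$ and all $b<\dim Y$. By Serre duality, this is equivalent to $H^b(Y,K_Y+A)=0$ for all such $A$ and all $b>0$.

\item We use the following consequence of Mori's cone theorem, valid in any characteristic (\cite[Theorem~1.24]{KoMo}): if $A$ is an ample line bundle on a smooth projective $n$-fold $Y$, then $K_Y+(n+1)A$ is nef. Hence $K_Y+cA$ is ample for every rational number $c>n+1$.
\end{itemize}

\section{Tango structures and cohomology}

\subsection{Tango structures}

The following notion goes back to Tango \cite{Tan}, Raynaud \cite{Ray} and Mukai \cite{Muk} when $q=p$. For the use of higher powers of $p$ on curves, see \cite{GZZ}.

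\begin{definition}\label{tango}
A {\em Tango structure of level $q$} on a family $V\to B$ consists of a line bundle $N$ and of charts $(U_\alpha,\nu_\alpha,f_\alpha)$ as follows. The $U_\alpha$ form an open covering of $V$, $\nu_\alpha$ is a generator of $N|_{U_\alpha}$, and $f_\alpha$ is a regular function on $U_\alpha$ such that $df_\alpha$ vanishes nowhere. On $U_\alpha\cap U_\beta$ we require
$$
\nu_\alpha=a_{\alpha\beta}\nu_\beta,\qquad f_\alpha=a_{\alpha\beta}^qf_\beta+b_{\alpha\beta}^q
$$
for a unit $a_{\alpha\beta}$ and a regular function $b_{\alpha\beta}$. We are free to refine the covering, and to replace $(\nu_\alpha,f_\alpha)$ by $(a\nu_\alpha,a^qf_\alpha)$ for a unit $a$.

Since $V$ is reduced, the substitutions $x_\alpha=a_{\alpha\beta}x_\beta+b_{\alpha\beta}$ satisfy the cocycle condition. They define a $\PP^1$-bundle $P\to V$ with a section at infinity $S_P$. The equations $x_\alpha^q=f_\alpha$ define a divisor $Y\subset P\setminus S_P$. We call $\pi\colon Y\to V$ the {\em associated cover}, and put
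$$
\tau_\alpha:=x_\alpha|_Y,\qquad T:=qN-K_V.
$$
\end{definition}

The morphism $\pi$ is a finite flat homeomorphism of degree $q$. As $df_\alpha$ has no zeros, $Y$ is smooth over $B$. The forms $dx_\alpha\in\omega_{P/V}$ transform like $\nu_\alpha$, and the equations $x_\alpha^q-f_\alpha$ transform like $\nu_\alpha^q$. Hence, by adjunction,
\begin{equation}\label{canon}
K_P=K_V+N-2S_P,\qquad \pi^*K_V=K_Y+(q-1)\pi^*N.
\end{equation}
The map $\nu_\alpha^q\mapsto df_\alpha$ makes $qN$ a subbundle of $\Omega^1_{V/B}$. In particular, $T=0$ for a family of curves. All these data restrict to the fibers.

\subsection{A resolution of the structure sheaf}

We put $w(2i):=ip$ and $w(2i+1):=ip+1$ for $i\ge0$. For $\mathbf a=(a_0,\dots,a_{e-1})\in\Z_{\ge0}^e$, we put
$$
|\mathbf a|:=\sum_i a_i,\qquad w(\mathbf a):=\sum_i p^iw(a_i).
$$
The next lemma is a twisted form of the resolution which computes the cohomology of the group scheme $\alpha_q$ (cf.\ \cite[Chapter~I.4]{Jan}).

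\begin{lemma}\label{resol}
There is an exact sequence $0\to\O_V\to I^0\to I^1\to\cdots$ with
$$
I^a=\bigoplus_{|\mathbf a|=a}\pi_*\O_Y\otimes N^{\otimes w(\mathbf a)}.
$$
If all entries of $\mathbf a$ are even, then the kernel of the differential on the summand indexed by $\mathbf a$ is $\O_V\otimes N^{\otimes w(\mathbf a)}$.
\end{lemma}

\begin{proof}
Let $D_\alpha^{(r)}$ be the $r$-th Hasse derivative on $\O_{U_\alpha}[x_\alpha]$, that is, the $\O_{U_\alpha}$-linear map $x_\alpha^l\mapsto\binom lr x_\alpha^{l-r}$. For $r<q$ it commutes with multiplication by $x_\alpha^q-f_\alpha$, and so it acts on $\pi_*\O_Y|_{U_\alpha}$. We have $D_\alpha^{(r)}=a_{\alpha\beta}^{-r}D_\beta^{(r)}$. Thus the maps $D_\alpha^{(p^i)}\otimes\nu_\alpha^{p^i}$ glue to
$$
D_i\colon\pi_*\O_Y\to\pi_*\O_Y\otimes N^{\otimes p^i}\qquad(0\le i<e).
$$
These operators commute and satisfy $D_i^p=0$. We define an $e$-fold complex with the terms in the statement by letting the differential in the $i$-th direction be $D_i$ when $a_i$ is even and $D_i^{p-1}$ when $a_i$ is odd. Let $I^\bullet$ be its total complex.

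Exactness can be checked on $U_\alpha$. If $r=\sum r_ip^i$ with $0\le r_i<p$, then $\prod D_i^{r_i}$ is a non-zero constant multiple of $D_\alpha^{(r)}$, and
$$
D_\alpha^{(r)}\tau_\alpha^{q-1}=(-1)^r\tau_\alpha^{q-1-r}.
$$
Therefore $\pi_*\O_Y|_{U_\alpha}$ is freely generated by $\tau_\alpha^{q-1}$ over $\O_{U_\alpha}\otimes_kR_0\otimes_k\dots\otimes_kR_{e-1}$, where $R_i:=k[D_i]/(D_i^p)$. The common kernel of the $D_i$ is $\O_{U_\alpha}\cdot1$. It follows that $I^\bullet|_{U_\alpha}$ is the tensor product over $k$ of $\O_{U_\alpha}$ and the complexes
$$
R_i\xrightarrow{D_i}R_i\xrightarrow{D_i^{p-1}}R_i\xrightarrow{D_i}\cdots,
$$
each of which resolves $k$. This proves exactness. If all $a_i$ are even, the differential on the summand indexed by $\mathbf a$ has the components $\pm D_0,\dots,\pm D_{e-1}$, which gives the last assertion.
\end{proof}

\begin{theorem}\label{cohthm}
Let $X$ be a smooth projective $n$-fold with a Tango structure of level $q$. Assume that $N$ is ample and that Kodaira vanishing holds on the associated cover $Y$. Let $j$ be an integer with $0<2j<n$ and $q>4j(n+2)$. Then $K_X$ is ample, $H^i(X,-jK_X)=0$ for $i<2j$, and
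$$
H^{2j}(X,-jK_X)\cong H^0(X,jT).
$$
\end{theorem}

\begin{proof}
Since $q-1>n+1$, the divisor $\pi^*K_X$ is ample by \eqref{canon}. Hence $K_X$ is ample. Lemma~\ref{resol} yields a spectral sequence
$$
E_1^{a,b}=\bigoplus_{|\mathbf a|=a}H^b\bigl(Y,\pi^*(w(\mathbf a)N-jK_X)\bigr)\Rightarrow H^{a+b}(X,-jK_X).
$$
Put $\mathbf a^*:=(0,\dots,0,2j)$, so that $w(\mathbf a^*)=jq$. Suppose that $|\mathbf a|\le2j$ and $\mathbf a\neq\mathbf a^*$. Then $a_{e-1}\le2j-1$. Since $w(a_i)\le pa_i/2$, we have
$$
w(\mathbf a)\le\frac q2a_{e-1}+\frac q4\sum_{i<e-1}a_i=\frac q4\bigl(|\mathbf a|+a_{e-1}\bigr)\le jq-\frac q4.
$$
By \eqref{canon},
$$
\pi^*(jK_X-w(\mathbf a)N)=j(K_Y+c\,\pi^*N),\qquad c=q-1-\frac{w(\mathbf a)}j.
$$
Here $c\ge q/(4j)-1>n+1$, so this line bundle is ample. Thus the summand of $E_1^{a,b}$ indexed by $\mathbf a$ vanishes for all $b<n$.

As $2j<n$, the only term of total degree at most $2j$ which can be non-zero is
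$$
E_1^{2j,0}=H^0(X,\pi_*\O_Y\otimes\O_X(jT)),
$$
coming from $\mathbf a^*$. Hence $H^i(X,-jK_X)=0$ for $i<2j$. No non-zero differential enters $E_r^{2j,0}$, and only $d_1$ can leave it. By the last assertion of Lemma~\ref{resol}, the kernel of $d_1$ is $H^0(X,jT)$.
\end{proof}

\section{The Raynaud--Mukai construction}

For $q=p$, the construction in this section and the description of the associated cover as a $\PP^1$-bundle are due to Mukai \cite{Muk}. We give the proofs, since we need them at level $q$ and over a base.

Let $V\to B$ be a family with a Tango structure of level $q$. Suppose that $N=\ell M$ for a line bundle $M$ and an integer $\ell\ge2$ prime to $p$. We may assume that $\nu_\alpha=\mu_\alpha^\ell$ for generators $\mu_\alpha$ of $M$. Write $\mu_\alpha=c_{\alpha\beta}\mu_\beta$. We take the normalization of $P|_{U_\alpha}$ in the extension
\begin{equation}\label{cover}
y_\alpha^\ell=x_\alpha^q-f_\alpha,
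\end{equation}
and glue these by $y_\alpha=c_{\alpha\beta}^qy_\beta$. This gives a cyclic cover $V'\to P$ of degree $\ell$. Let $S$ and $\Gamma$ be the reduced inverse images of $S_P$ and $Y$, respectively.

\begin{proposition}\label{step}
The morphism $V'\to B$ is a family, and it carries a Tango structure of level $q$ with line bundle $N'=M+(\ell-1)S$, whose charts away from $S$ are given by $(\mu_\alpha,y_\alpha)$. Their formation commutes with restriction to fibers. Moreover:

\smallskip
\noindent
$(1)$ $\Gamma\sim qS-qM$, and $T':=qN'-K_{V'}$ is equal to $T+(\ell+1)S-\ell M$. In particular, if $\ell\equiv-1\pmod q$, then
$$
T'=T+M+\frac{\ell+1}q\,\Gamma.
$$

\noindent
$(2)$ If $N$ is ample on the fibers, then so is $N'$.

\smallskip
\noindent
$(3)$ If $B=\Spec k$ and Kodaira vanishing holds on $Y$, then it holds on the associated cover $Y'$ of $V'$.
\end{proposition}

\begin{proof}
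We drop the index $\alpha$ in local computations. The differential of the equation \eqref{cover} is $\ell y^{\ell-1}dy+df$. Since $df$ has no zeros, \eqref{cover} defines a hypersurface in $U\times\Af^2$ which is smooth over $B$ and on which $dy$ has no zeros. This hypersurface is the part of $V'\setminus S$ over $U$.

To describe $V'$ near $S$, choose integers $r$ and $s$ with $qr-\ell s=1$. Note that $p\nmid s$. Put
$$
\xi:=x^{-1},\qquad\eta:=1-\xi^qf,\qquad z:=x^sy^{-r}.
$$
The function $\eta$ is a unit near $S_P$, and $y^\ell=x^q\eta$ gives
\begin{equation}\label{infinity}
z^\ell=\xi\eta^{-r},\qquad y=z^{-q}\eta^{-s}.
\end{equation}
Hence $V'$ is defined near $S$ by the first of these equations. It is smooth over $B$, and $S=\{z=0\}$ maps isomorphically onto $V$. The fibers of $V'\to B$ are connected because the cover is totally ramified along $S$. By \eqref{infinity},
\begin{equation}\label{newchart}
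y=(z^{-1})^q+(z^{\ell-1})^qf',\qquad f':=\eta^{qr}\,\frac{\eta^{-s}-1}{\xi^q}\equiv sf\pmod{\xi^q}.
\end{equation}
Thus $f'$ is regular and $df'$ has no zeros in a neighborhood of $S$. We take $(\mu_\alpha,y_\alpha)$ as charts away from $S$, and $(z_\alpha^{1-\ell}\mu_\alpha,f'_\alpha)$ as charts near $S$. By \eqref{newchart}, any two of them are related as in Definition~\ref{tango}, with a unit $a$ and a rational function $b$. Since $b^q$ is regular on the overlap and $V'$ is normal, $b$ is regular. This is the required Tango structure. The local equations show the compatibility with restriction to fibers.

(1) The $y_\alpha\mu_\alpha^{-q}$ form a rational section of $-qM$ with divisor $\Gamma-qS$. By \eqref{canon} and the Hurwitz formula,
$$
K_{V'}=K_V+\ell M-2\ell S+(\ell-1)(S+\Gamma).
$$
Substituting $\Gamma\sim qS-qM$, we obtain
$$
qN'-K_{V'}=q\ell M-K_V+(\ell+1)S-\ell M.
$$

(2) We may assume that $B=\Spec k$. On $S$ we have $z_\alpha/z_\beta=c_{\alpha\beta}^{\ell s-qr}=c_{\alpha\beta}^{-1}$. Hence $\O(S)|_S\cong M$ is ample, and $S$ is nef. Since $\ell S$ is the pull-back of $S_P$, the divisor $S$ is ample over $V$. So $S+aM$ is ample for $a\gg0$, and so is $aN'=(S+aM)+(a\ell-a-1)S$.

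(3) Let $g\colon Q\to Y$ be the $\PP^1$-bundle with fiber coordinates $\sigma_\alpha=c_{\alpha\beta}\sigma_\beta$. The formulas
$$
x_\alpha=\tau_\alpha+\sigma_\alpha^\ell,\qquad y_\alpha=\sigma_\alpha^q
$$
are compatible with the gluing and satisfy \eqref{cover}. The first defines a finite morphism $Q\to P$, and the second lifts it to $V'$ since $Q$ is normal. We have $k(Q)=k(V')(\sigma_\alpha)=k(Y')$. Both $Q$ and $Y'$ are normal and finite over $V'$, whence $Y'\cong Q$.

Let $Z_0$ and $Z_\infty$ be the sections $\sigma=0$ and $\sigma=\infty$. Then $K_Q=K_Y+M-2Z_\infty$, and $g_*\O(aZ_\infty)=\bigoplus_{i=0}^a\O_Y(iM)$ for $a\ge0$. Any ample line bundle on $Q$ has the form $A=aZ_\infty+g^*A_0$ with $a\ge1$. Its restrictions $A_0$ and $A_0+aM$ to $Z_0$ and $Z_\infty$ are ample. Hence $A_0+iM$ is ample for $0\le i\le a$, and
$$
H^b(Q,K_Q+A)=\bigoplus_{i=1}^{a-1}H^b(Y,K_Y+A_0+iM)=0
$$
for $b>0$.
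\end{proof}

Restricting the equation \eqref{cover} to a section of $P$, we get a way to produce new Tango curves from old ones:

\begin{lemma}\label{curvecover}
Assume moreover that $V\to B$ is a family of curves. Let $\gamma\colon V\to P$ be a section with $\gamma^*S_P=\ell\Delta$, where $\Delta$ is an effective divisor containing no fiber and $\ell\deg\Delta>\deg N$ on the fibers. Then there exist a family of curves $\cC\to B$, a finite flat $B$-morphism $\rho\colon\cC\to V$ of degree $\ell$, and a Tango structure of level $q$ on $\cC$ with line bundle $\rho^*(M+(\ell-1)\Delta)$.
\end{lemma}

\begin{proof}
We regard $x_\alpha$ as a rational function on $V$ via $\gamma$, and define $\cC$ by normalizing in \eqref{cover} and gluing as before. Away from $\Delta$, the same computation shows that $\cC$ is smooth over $B$ and that $dy$ has no zeros. Near $\Delta$, the function $\xi$ is a unit times the $\ell$-th power of a local equation of $\Delta$. By \eqref{infinity}, $\rho$ is \'etale there and $z$ is a local equation of $\rho^*\Delta$. By \eqref{newchart}, $df'=s\,df\neq0$ at each point over $\Delta$. Hence the same charts define a Tango structure.

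On each fiber, the $(x_\alpha^q-f_\alpha)\nu_\alpha^{-q}$ form a rational section of $-qN$ with pole divisor $q\ell\Delta$. It has a zero by the assumption on degrees, and its zeros are simple because $df_\alpha$ has none. So $\rho$ is totally ramified at some point of each fiber, and the fibers of $\cC$ are connected.
\end{proof}

\section{A family of Tango curves}

We begin with a curve of the kind used in \cite{Muk} and \cite{GZZ}.

\begin{example}\label{basecurve}
Let $q\ge4$, and let $h\ge1$ be prime to $q-1$. Let $D$ be the smooth projective model of
$$
v^{q-1}=u^{qh}-u.
$$
The affine curve is smooth, and $dv$ has no zeros on it since $du=v^{q-2}dv$. There is a single point $\infty$ at infinity, where $u$ and $v$ have poles of order $q-1$ and $qh$. The function $b:=v/u^h$ has a pole of order $h$ at $\infty$, and $v-b^q=vu^{1-qh}$ vanishes there to order $q\kappa+1$, where
$$
\kappa:=(q-2)h-1\ge h.
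$$
If $\zeta$ is a local parameter at $\infty$, we can therefore write $v=(\zeta^\kappa)^qf_\infty+b^q$ with another local parameter $f_\infty$. The charts $(1,v)$ on $D\setminus\{\infty\}$ and $(\zeta^{-\kappa},f_\infty)$ near $\infty$ form a Tango structure of level $q$ with line bundle $\O_D(\kappa\infty)$. In particular, $2g(D)-2=q\kappa$.
\end{example}

\begin{lemma}\label{nopole}
Let $t\in D\setminus\{\infty\}$ be a point with $v(t)\neq0$. If $a,a'\ge0$ and $a+(q-1)a'<qh$, then every function in $H^0(D,a\infty+a't)$ is regular at $t$.
\end{lemma}

\begin{proof}
Let $\psi$ be such a function. Then $(u-u(t))^{a'}\psi$ is regular away from $\infty$, and its pole at $\infty$ has order less than $qh$. The monomials $u^iv^l$ with $0\le l\le q-2$ form a basis of the affine coordinate ring and have distinct pole orders. Hence $\psi\in k(u)$. The fiber of $u$ through $t$ consists of $q-1\ge2$ points, and $\psi$ is regular at those other than $t$. So $\psi$ is regular at $t$.
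\end{proof}

The conclusion fails at the point $u=v=0$, which is the only pole of $1/u$. This is the source of the jump.

\begin{proposition}\label{curves}
Let $q\ge4$ and $\delta\ge1$, and let $L$ be a positive integer prime to $q(q-1)(q-2)$. Then there exist a family of curves $\cC\to B$ over a pointed curve $(B,0)$, a line bundle $\lambda$ on $\cC$, and a Tango structure of level $q$ on $\cC$ with line bundle $L\lambda$, such that:

\smallskip
\noindent
$(\mathrm i)$ On every fiber, $\lambda$ has positive degree and a non-zero section.

\smallskip
\noindent
$(\mathrm{ii})$ For each integer $r$ with $1\le r\le L/(4q^2)$, there is a $\delta$-dimensional subspace $W_r\subset H^0(C_0,r\lambda)$ with the following property: if $0\neq\psi\in W_r$, then $\psi^q$ does not extend to a section of $qr\lambda$ over any neighborhood of $0\in B$.
\end{proposition}

\begin{proof}
Fix a prime $\ell>q$. By the Chinese remainder theorem, there is an integer $h\ge\ell L\delta$ with
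$$
h\equiv1\pmod{q-1},\qquad(q-2)h\equiv1\pmod{\ell L}.
$$
Let $D$ be the curve in Example~\ref{basecurve}. Then $\kappa=\ell L\kappa_0$ for a positive integer $\kappa_0$. Let $0\in D$ be the point $u=v=0$, and let $B\subset D\setminus\{\infty\}$ be an affine neighborhood of $0$, which we shrink freely. The constant family $V:=D\times B$ has a Tango structure and two disjoint sections, namely $\Sigma_\infty:=\{\infty\}\times B$ and the diagonal $\Sigma$. Its line bundle is $\ell M$ with $M:=L\kappa_0\Sigma_\infty$.

The divisor $(2q-1)\kappa\Sigma_\infty+\ell Lq\delta\Sigma$ has degree at least $2g(D)$ on the fibers. It is thus non-special and base point free on each of them. After shrinking $B$, its line bundle has a section with no zeros on $\Sigma_\infty\cup\Sigma$. We view this section as a rational function $G$ on $V$, and define a section $\gamma$ of $P$ by $x=G$ in the chart $(1,v)$. In the chart at infinity, $\gamma$ is given by $(G-b)/\zeta^\kappa$. Since $h<(2q-1)\kappa$, this is a unit times $\zeta^{-2q\kappa}$. So $\gamma$ is a morphism, and
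$$
\gamma^*S_P=\ell\Delta,\qquad\Delta:=L(2q\kappa_0\Sigma_\infty+q\delta\Sigma).
$$
Lemma~\ref{curvecover} gives $\rho\colon\cC\to V$ and a Tango structure with line bundle $L\lambda$, where $\lambda:=\rho^*\O_V(\Lambda)$ and
$$
\Lambda:=\bigl(1+2q(\ell-1)\bigr)\kappa_0\Sigma_\infty+(\ell-1)q\delta\Sigma.
$$
This proves (i).

Write $qr\Lambda=a\Sigma_\infty+a'\Sigma$. The bound on $r$ gives
$$
a\le2q^2r\ell\kappa_0\le\frac\kappa2<\frac{qh}2,\qquad a'\le q^2r\ell\delta\le\frac h4.
$$
By Lemma~\ref{nopole} applied to general fibers, a function in $H^0(V,qr\Lambda)$ has no pole along $\Sigma$, however we shrink $B$. Its restriction to $D\times\{0\}$ is therefore regular at the point $0\in D$.

The function $u$ vanishes only at $0$, to order $q-1$. Hence $u^{-1},\dots,u^{-\delta}$ are sections of $r\Lambda|_{D\times\{0\}}$. Let $W_r$ be the span of their pull-backs to $C_0$. Suppose that $\psi=\rho^*\psi_0\in W_r$ is non-zero and that $\psi^q$ extends. Applying $\ell^{-1}$ times the trace of $\rho$, we obtain a section of $qr\Lambda$ which extends $\psi_0^q$. This is impossible, since $\psi_0^q$ has a pole at $0$.
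\end{proof}

\section{Applications to pluricanonical systems}

\begin{theorem}\label{main}
Let $n\ge3$ and $\delta\ge1$. There exists a family $\cX\to B$ of $n$-folds over a pointed curve $(B,0)$ such that all $K_{X_t}$ are ample and the following hold for every integer $j$ with $0<2j<n$:

\smallskip
\noindent
$(1)$ $H^i(X_t,(j+1)K_{X_t})=0$ for all $t$ and all $i>n-2j$.

\smallskip
\noindent
$(2)$ $H^{n-2j}(X_t,(j+1)K_{X_t})\neq0$ for all $t$.

\smallskip
\noindent
$(3)$ $h^{n-2j}(X_0,(j+1)K_{X_0})\ge h^{n-2j}(X_t,(j+1)K_{X_t})+\delta$ for all $t\neq0$.
\end{theorem}

\begin{proof}
{\em Step 1: the construction.} Fix a power $q>2n(n+2)$ of $p$. By Dirichlet's theorem, we can successively choose primes $\ell_{n-1},\ell_{n-2},\dots,\ell_1$, all greater than $4n^2q^2$, such that
$$
\ell_i\equiv-1\pmod q,\qquad\ell_i\equiv1\pmod{L_i},
$$
where $L_i:=\ell_{i+1}\cdots\ell_{n-1}$ for $0\le i\le n-1$ (so $L_{n-1}=1$). Let $\cC\to B$ and $\lambda$ be given by Proposition~\ref{curves} for $L=L_0$.

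We define families $V_1,\dots,V_n$ with Tango structures whose line bundles have the form $N_i=L_{i-1}\lambda_i$. We start with $V_1:=\cC$ and $\lambda_1:=\lambda$. Given $V_i$ with $i<n$, we apply Proposition~\ref{step} with $\ell=\ell_i$ and $M=L_i\lambda_i$. This gives $V_{i+1}$ and divisors $S_i$ and $\Gamma_i$ on it, and
$$
N_{i+1}=L_i\lambda_i+(\ell_i-1)S_i=L_i\lambda_{i+1},\qquad\lambda_{i+1}:=\lambda_i+\frac{\ell_i-1}{L_i}S_i.
$$
Put $\cX:=V_n$ and $T:=qN_n-K_{\cX}$, and let $\varphi\colon\cX\to\cC$ be the projection.

Kodaira vanishing holds on curves. Hence, by Proposition~\ref{step} (2) and (3), Theorem~\ref{cohthm} applies to every fiber $X_t$ and every $j$ with $0<2j<n$. It shows that $K_{X_t}$ is ample. Together with Serre duality, it gives (1) and
\begin{equation}\label{dual}
h^{n-2j}(X_t,(j+1)K_{X_t})=h^0(X_t,jT).
\end{equation}

\smallskip
\noindent
{\em Step 2: non-vanishing.} We have $qN_1=K_{\cC}$, and so Proposition~\ref{step} (1) gives
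$$
T=\sum_{i=1}^{n-1}\Bigl(L_i\lambda_i+\frac{\ell_i+1}q\Gamma_i\Bigr)=\varphi^*(r_0\lambda)+E,\qquad r_0:=L_1+\dots+L_{n-1}.
$$
Here $E$ is an effective integral combination of the pull-backs of the $S_i$ and the $\Gamma_i$, and it contains no fiber $X_t$. We regard sections of $jT$ as rational sections of $\varphi^*(r\lambda)$, $r:=jr_0$, with poles bounded by $jE$. Then pull-back gives an injection
$$
\varphi^*\colon H^0(C_t,r\lambda)\hookrightarrow H^0(X_t,jT).
$$
Now (2) follows from \eqref{dual} and Proposition~\ref{curves} (i).

\smallskip
\noindent
{\em Step 3: the jump.} We have $r\le n^2L_1=n^2L_0/\ell_1\le L_0/(4q^2)$, so the space $W_r$ is defined. We claim that for $0\neq\psi\in W_r$, the section $\varphi^*\psi$ of $jT|_{X_0}$ does not extend over any neighborhood of $0\in B$.

Let $\cX^\circ$ be the complement in $\cX$ of the pull-backs of $S_1,\dots,S_{n-1}$. We may assume that the charts of $\cC$ are $(U_\alpha,\theta_\alpha^{L_0},f_\alpha)$, where $U_\alpha$ is affine and $\theta_\alpha$ generates $\lambda$. By construction, the part of $\cX^\circ$ over $U_\alpha$ is defined in $U_\alpha\times\Af^{2n-2}$ by
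$$
x_i^q=y_i^{\ell_i}+y_{i-1}\quad(1\le i\le n-1),\qquad y_0:=f_\alpha.
$$
Its coordinate ring is thus free over the polynomial ring $\O(U_\alpha)[y_1,\dots,y_{n-1}]$, and the $q$-th power of each of its elements lies in this polynomial ring. The same holds on each fiber. A change of chart multiplies $y_i$ by $(\theta_\alpha/\theta_\beta)^{qL_i}$ for $i\ge1$, and this is a unit coming from $\cC$.

Suppose that, after shrinking $B$, a section $\Psi$ of $jT$ extends $\varphi^*\psi$. On $\cX^\circ$ the divisor $E$ is defined by a monomial in the $y_i$. Hence, over $U_\alpha$,
$$
\Psi^q\in\O(U_\alpha)[y_1^{\pm1},\dots,y_{n-1}^{\pm1}]\cdot\theta_\alpha^{qr}.
$$
The constant term of this Laurent polynomial does not depend on the chart. So the constant terms glue to a section of $qr\lambda$ on $\cC$. Its restriction to $C_0$ is the constant term of $(\varphi^*\psi)^q$, namely $\psi^q$. This contradicts Proposition~\ref{curves} (ii), and the claim is proved.

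The direct image of $\O(jT)$ on the curve $B$ is locally free, and its fiber at $0$ injects into $H^0(X_0,jT)$. The image consists of the sections which extend, and its dimension is $h^0(X_t,jT)$ for general $t$. By the claim, it meets $\varphi^*W_r$ only in $0$. Thus $h^0(X_0,jT)\ge h^0(X_t,jT)+\delta$ for general $t$. Removing finitely many points from $B\setminus\{0\}$ and using \eqref{dual}, we obtain (3).
\end{proof}

\begin{corollary}\label{vancor}
Let $i\ge1$, $m\ge2$ and $n\ge i+2m-2$. Then there exists a smooth projective $n$-fold $X$ with $K_X$ ample and $H^i(X,mK_X)\neq0$.
\end{corollary}

\begin{proof}
For $n=i+2m-2$, this is Theorem~\ref{main} (2) with $j=m-1$. For larger $n$, take the product with curves of genus $2$ and use the K\"unneth formula.
\end{proof}

\begin{corollary}\label{plurcor}
Let $m\ge2$, $n\ge2m-1$ and $\delta\ge1$. Then there exists a family $\cX\to B$ of $n$-folds over a pointed curve $(B,0)$ such that every $K_{X_t}$ is ample and $P_m(X_0)\ge P_m(X_t)+\delta$ for all $t\neq0$.
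\end{corollary}

\begin{proof}
First let $n=2m-1$, and apply Theorem~\ref{main} with $j=m-1$. By (1),
$$
P_m(X_t)=\chi(X_t,mK_{X_t})+h^1(X_t,mK_{X_t}).
$$
The Euler characteristic does not depend on $t$, so the assertion follows from (3). For larger $n$, take the product with fixed curves of genus $2$. Each such factor multiplies $P_m$ by $2m-1$.
\end{proof}

\begin{remark}
(1) Suppose that an integer $m_0$ has the property that $P_m$ is deformation invariant for all $m\ge m_0$ and all smooth canonically polarized $n$-folds of a given positive characteristic, where $n\ge3$. Then $m_0>(n+1)/2$ by Corollary~\ref{plurcor}. By Corollary~\ref{vancor}, the same bound applies to the vanishing of $H^1(mK_X)$. In particular, no such threshold is independent of the dimension.

\smallskip
\noindent
(2) The inclusion $qN\subset\Omega^1_X$ makes $T$ a subbundle of $\Omega^1_X(-K_X)\cong\bigwedge^{n-1}\mathcal T_X$, where $\mathcal T_X$ is the tangent bundle. For our threefolds, \eqref{dual} therefore says that $P_2(X)-\chi(2K_X)$ is the dimension of the space of global bivector fields tangent to the foliation $df_\alpha=0$.
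\end{remark}

\begin{thebibliography}{99}

\bibitem{Bri}
I. Brivio, Invariance of plurigenera fails in positive and mixed characteristic, arXiv:2011.10226.

\bibitem{Eke}
T. Ekedahl, Canonical models of surfaces of general type in positive characteristic, Publ.\ Math.\ IHES \textbf{67} (1988), 97--144.

\bibitem{Eno}
M. Enokizono, Vanishing theorems and adjoint linear systems on normal surfaces in positive characteristic, arXiv preprint, 2021.

\bibitem{GZZ}
Y. Gu, L. Zhang and Y. Zhang, Counterexamples to Fujita's conjecture on surfaces in positive characteristic, arXiv:2002.04584.

\bibitem{Jan}
J. C. Jantzen, {\em Representations of algebraic groups}, second edition, Math.\ Surveys Monogr.\ \textbf{107}, Amer.\ Math.\ Soc., 2003.

\bibitem{KaUe}
T. Katsura and K. Ueno, On elliptic surfaces in characteristic $p$, Math.\ Ann.\ \textbf{272} (1985), 291--330.

\bibitem{Kol}
J. Koll\'ar, {\em Rational curves on algebraic varieties}, Ergeb.\ Math.\ Grenzgeb.\ (3) \textbf{32}, Springer-Verlag, 1996.

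\bibitem{Kol2}
J. Koll\'ar, Families of stable 3-folds in positive characteristic, \'Epijournal G\'eom.\ Alg\'ebrique \textbf{7} (2023), Article No.\ 6.

\bibitem{KoMo}
J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Tracts in Math.\ \textbf{134}, Cambridge Univ.\ Press, 1998.

\bibitem{Kov}
S. J. Kov\'acs, Non-Cohen--Macaulay canonical singularities, arXiv:1703.02080.

\bibitem{LaRa}
N. Lauritzen and A. P. Rao, Elementary counterexamples to Kodaira vanishing in prime characteristic, arXiv:alg-geom/9604012.

\bibitem{Muk}
S. Mukai, Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics, Kyoto J.\ Math.\ \textbf{53} (2013), 515--532.

\bibitem{Ray}
M. Raynaud, Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$, in: {\em C. P. Ramanujam -- A Tribute}, Springer-Verlag, 1978, pp.\ 273--278.

\bibitem{Siu}
Y.-T. Siu, Invariance of plurigenera, Invent.\ Math.\ \textbf{134} (1998), 661--673.

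\bibitem{Suh}
J. Suh, Plurigenera of general type surfaces in mixed characteristic, Compos.\ Math.\ \textbf{144} (2008), 1214--1226.

\bibitem{Tan}
H. Tango, On the behavior of extensions of vector bundles under the Frobenius map, Nagoya Math.\ J.\ \textbf{48} (1972), 73--89.

\bibitem{Tot}
B. Totaro, The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay, J.\ Alg.\ Geom.\ \textbf{28} (2019), 751--771.

\end{thebibliography}
\end{document}
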